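\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\title{Functors on finite sets and the cohomology of $\mathcal{M}_g$ above the middle degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Pbar}{\overline{P}}
\newcommand{\GC}{\mathsf{GC}}
\newcommand{\G}{\mathsf{G}}
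\newcommand{\E}{\mathcal{E}}
\newcommand{\Or}{\mathsf{Or}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ah}{\widehat{A}}
\newcommand{\Bh}{\widehat{B}}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Holomorphic forms on the moduli spaces of stable pointed curves of genus one are described by the exterior powers of the augmentation ideal functor on non-empty finite sets. We show that, in every weight, the graph complex of this functor is a direct summand of the complex that computes the compactly supported cohomology of $\M_g$. We detect its homology using a Koszul complex and a change of base point.

It follows that $H^j(\M_g;\Q)$ is non-zero for all $3g+6\leq j\leq 4g-14$, and that its dimension grows super-exponentially along every ray $j\sim\lambda g$ with $3<\lambda<4$. In degree $4g-6-k$ the growth is at least exponential for every $k\geq 8$; this proves a conjecture of Payne and Willwacher.
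\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the rational cohomology of the moduli space $\M_g$ of smooth curves of genus $g$, in the degrees between its complex dimension $3g-3$ and its virtual cohomological dimension $4g-5$ \cite{Harer}. The cohomology vanishes in degree $4g-5$ \cite{CFP,MSS}. The total Betti number grows super-exponentially with $g$ \cite{HZ}, but this is known from the Euler characteristic, which does not locate the classes.

Our main result gives non-vanishing in all but a bounded number of these degrees, with lower bounds for the dimensions. Write $\beta_0\approx 1.3247$ for the real root of $t^3-t-1$.

\begin{THM}[Theorem \ref{thm:main}]
\label{THM:main}
\
\begin{enumerate}
\item $H^j(\M_g;\Q)\neq 0$ whenever $3g+6\leq j\leq 4g-14$.
\item For $k\geq 8$ and $1<\beta<\beta_0$, one has $\dim H^{4g-6-k}(\M_g;\Q)>\beta^g$ for all large $g$.
\item There is a constant $c>0$ such that
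\[
\dim H^j(\M_g;\Q)\geq (cn)^n \qquad\mbox{whenever } n:=\min(j-3g,\,4g-j)\geq 14.
\]
\end{enumerate}
\end{THM}

By Poincar\'e duality, $H^{4g-6-k}(\M_g)$ is dual to $H_c^{2g+k}(\M_g)$. Payne and Willwacher \cite{PW11} conjectured that the dimension of this group grows at least exponentially with $g$ for all but finitely many $k\in\N$. The second part of the Theorem proves this. Adding the known cases $k=0$ \cite{CGP} and $k\in\{2,3,5,6\}$ \cite{PW2,PW11} gives:

\begin{COR}
\label{COR:PW}
The dimension of $H_c^{2g+k}(\M_g;\Q)$ grows at least exponentially with $g$ for every $k\in\N\setminus\{1,4,7\}$.
\end{COR}

The three remaining values are not decided here.

Earlier work proceeds one weight at a time. Chan, Galatius and Payne \cite{CGP} identified the weight zero part of $H_c^*(\M_g)$ with the cohomology of Kontsevich's graph complex $\GC_g$. Payne and Willwacher treated weights $2$ and $11$, obtaining exponential growth for $0\leq k\leq 53$ outside $\{1,4,7,20,51\}$ \cite{PW2,PW11}. Canning, Larson, Payne and Willwacher studied further weights, up to $19$, and enlarged this finite list \cite{CLPW1,CLPW2}. These calculations start from a description of the relevant part of $H^a(\Mbar_{h,n})$ for all $h$ and $n$, which is available only for small $a$. Borinsky \cite{Bor} showed that the weight zero part is super-exponentially large, again by an Euler characteristic. To our knowledge, exponential growth was known for only finitely many $k$, and super-exponential growth was not known in any specified degree.

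We avoid the restriction on the weight by showing that the contribution of genus one always splits off. For a non-empty finite set $X$, let $\Pbar(X)$ be the kernel of the augmentation $\C[X]\to\C$. To a functor $F$ on non-empty finite sets, Section \ref{sect:graphs} associates chain complexes $\G_\gamma(F)$ of rooted graphs of genus $\gamma$. Let $S_w$ be the space of cusp forms of weight $w$ for $\mathrm{SL}_2(\mathbb{Z})$.

\begin{THM}[Theorem \ref{thm:summand}]
\label{THM:summand}
For $g\geq 2$, $a\geq 3$ and $p\in\N$, the component of Hodge type $(a,0)$ of $\gr^W_aH_c^{a+p}(\M_g)$ has a direct summand isomorphic to
\[
S_{a+1}\otimes H_p\big(\G_{g-1}(\Lambda^{a-1}\Pbar)\big)^\vee .
\]
\end{THM}

Letting $a$ vary, we find that each class of weight zero propagates to a whole cone of pairs $(g,k)$:

\begin{THM}[Theorem \ref{thm:propagation}]
\label{THM:propagation}
Let $\ell\geq 3$ and $0\leq r\leq \ell-3$. If $k\geq r+8$ and $g-k\geq \ell-r+9$, then
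\[
\dim H_c^{2g+k}(\M_g)\geq 2\dim H_{2\ell+r}(\GC_\ell).
\]
\end{THM}

The method has features in common with that of Powell and Vespa \cite{PV} for the tensor powers of $\Pbar$. They observe that $\Pbar$ splits off from $\C[-]$ once a base point is chosen, and they recover unpointed information by adjoining base points and comparing the resulting maps. They then gain access to a kernel that cannot be calculated directly by placing it in a Koszul complex. Base points and a Koszul complex also appear here, although none of their theorems is needed.

In low weight, the relevance of functors on finite sets to holomorphic forms is established in \cite{CLPW2}, following \cite{CLP}; both papers use restriction to boundary strata to prove vanishing. For $a=11$, the complex in Theorem \ref{THM:summand} is that of \cite{PW11}. Its Koszul resolution, the comparison with hairy graphs, and the use of tripods and one-haired graphs to build classes all go back to that paper. Maps that reattach half-edges, as in Section \ref{subsect:base}, also occur in \cite{TW}.

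\bigskip
{\bf Strategy of proof and organization of the paper.}
\begin{enumerate}
\item Section \ref{sect:functors} gives the two properties of $\Lambda^m\Pbar$ that we need. One is a vanishing statement involving two added base points.
\item In Section \ref{sect:forms}, the two branches of a node serve as these base points. We deduce that holomorphic forms in higher genus restrict to zero in genus one.
\item Section \ref{sect:graphs} introduces $\G_\gamma(F)$ and proves Theorem \ref{THM:summand}.
\item Section \ref{sect:koszul} is the core of the paper. The homology of $\G_\gamma(\Lambda^m\Pbar)$ is bounded below by the rank of a Koszul differential. Using the root as a base point for the set of vertices, we show that this differential is non-zero on explicit products.
\item Section \ref{sect:bounds} deduces Theorems \ref{THM:propagation} and \ref{THM:main}. The results on $\GC_\ell$ that it quotes are stated in Appendix \ref{sect:GC}.
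\end{enumerate}

\tableofcontents

\subsection{Notation}
\begin{itemize}
\item Vector spaces and cohomology are over $\C$ unless indicated otherwise, and $(-)^\vee$ is the dual. Moduli spaces are Deligne--Mumford stacks.
\item $\N$ is the set of non-negative integers.
\item For a finite set $E$, put $\Or(E):=\Lambda^{|E|}\C[E]$. For $f\in E$, the odd derivation $\partial/\partial f$ of $\Lambda^*\C[E]$ is written $\iota_f$.
\item $\Sym$ denotes the free graded-commutative algebra.
\item Graphs may have loops and multiple edges; $\val(v)$ is the number of half-edges at the vertex $v$.
\end{itemize}

\section{Functors on non-empty finite sets}
\label{sect:functors}

This section records the properties of the augmentation ideal functor that are used later. Functors are defined on non-empty finite sets and all maps, and take finite-dimensional values.

\begin{defn}
Let $P$ be the functor $X\mapsto\C[X]$, and $\Pbar\subset P$ the kernel of the augmentation $P\to\C$. The Koszul differential $\partial:\Lambda^{m+1}P\to\Lambda^mP$ is contraction with the augmentation.
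\end{defn}

\begin{lem}
\label{lem:factor}
The Koszul differential factors as $\Lambda^{m+1}P\to\Lambda^m\Pbar\hookrightarrow\Lambda^mP$.
\end{lem}

\begin{proof}
A base point $x\in X$ gives $P(X)=\Pbar(X)\oplus\C x$. For $\omega\in\Lambda^*\Pbar(X)$, one has $\partial\omega=0$ and $\partial(x\wedge\omega)=\omega$.
\end{proof}

Now adjoin two base points $p,q$ to a finite set $X$. For $x\in X$, there are two maps
\[
X\amalg\{p,q\}\rightrightarrows(X\setminus\{x\})\amalg\{p,q\},
\]
which send $x$ to $p$ and to $q$ respectively, and fix the other elements.

\begin{prop}
\label{prop:two_points}
Let $m\geq 2$, and let $\zeta\in\Lambda^m\Pbar(X\amalg\{p,q\})$ be invariant under the transposition of $p$ and $q$. If, for every $x\in X$, the two maps above send $\zeta$ to the same element, then $\zeta=0$.
\end{prop}

\begin{proof}
Consider $\zeta$ as an element of $\Lambda^m\C[X\amalg\{p,q\}]$. Invariance means that it lies in $\Lambda^m(\C[X]\oplus\C(p+q))$. For $x\in X$, write $\zeta=\zeta_0+x\wedge\zeta_1$, with $\zeta_0,\zeta_1$ in the exterior algebra on $\C[X\setminus\{x\}]\oplus\C(p+q)$. The two images of $\zeta$ differ by $(p-q)\wedge\zeta_1$, so $\zeta_1=0$. This holds for all $x$, hence $\zeta\in\Lambda^m(\C(p+q))=0$.
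\end{proof}

\section{Holomorphic forms in genus one}
\label{sect:forms}

We first recall the description of the holomorphic forms on $\Mbar_{1,X}$. We then show that none of them is obtained by restriction from higher genus.

A surjection $f:X\to Y$ gives a morphism $\Mbar_{1,Y}\to\Mbar_{1,X}$: at each $y$ with $|f^{-1}(y)|\geq 2$, attach a fixed stable rational curve carrying the markings $f^{-1}(y)$. The induced map $f^\sharp:H^{a,0}(\Mbar_{1,X})\to H^{a,0}(\Mbar_{1,Y})$ does not depend on the chosen curves, since their moduli spaces are connected.

The following is known (cf. \cite{CLP,CLPW2}). We include the argument to make the naturality clear.

\begin{prop}
\label{prop:genus_one}
For $a\geq 3$, there are isomorphisms $H^{a,0}(\Mbar_{1,X})\cong S_{a+1}\otimes\Lambda^{a-1}\Pbar(X)$ under which $f^\sharp$ corresponds to $\mathrm{id}\otimes\Lambda^{a-1}\Pbar(f)$.
\end{prop}

\begin{proof}
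For a smooth stack, the part of type $(a,0)$ of $\gr^W_aH^a$ is unchanged on passing to a dense open substack. Indeed, cohomology with support in a closed substack of positive codimension has only Hodge types $(i,j)$ with $i,j\geq 1$.

Let $Q_X$ be the stack of smooth curves of genus one with points indexed by $X$, not necessarily distinct. Contracting rational tails gives a birational morphism to $Q_X$ from the open substack of $\Mbar_{1,X}$ of curves that have a smooth component of genus one. These morphisms are compatible with surjections. Hence we may replace $\Mbar_{1,X}$ by $Q_X$.

The Jacobian makes $Q_X$ an abelian scheme over $\M_{1,1}$, with fibre $E^X/E$ over $E$. The first cohomology of the fibre is $\mathbb{V}\otimes\Pbar(X)$, naturally in $X$, where $\mathbb{V}=H^1(E)$. The coarse space of $\M_{1,1}$ is an affine curve, so the Leray spectral sequence expresses $H^a(Q_X)$ in terms of
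\[
H^0\big(\M_{1,1},\Lambda^a(\mathbb{V}\otimes\Pbar(X))\big)
\quad\mbox{and}\quad
H^1\big(\M_{1,1},\Lambda^{a-1}(\mathbb{V}\otimes\Pbar(X))\big).
\]
The first group has type $(a/2,a/2)$. By the Cauchy formula, $\Lambda^{a-1}(\mathbb{V}\otimes\Pbar(X))$ is the sum of $\Sym^{a-1}\mathbb{V}\otimes\Lambda^{a-1}\Pbar(X)$ and of copies of $\Sym^{a-1-2i}\mathbb{V}(-i)$ with $i\geq 1$. The latter contribute nothing of type $(a,0)$. By the Eichler--Shimura isomorphism, the part of type $(a,0)$ of $H^1(\M_{1,1},\Sym^{a-1}\mathbb{V})$ is $S_{a+1}$.
\end{proof}

\begin{prop}
\label{prop:vanishing}
For $a\geq 3$, the following morphisms induce zero on $H^{a,0}$:
\begin{enumerate}
\item the morphism $\xi:\Mbar_{1,X\amalg\{p,q\}}\to\Mbar_{2,X}$ that glues $p$ to $q$;
\item for $h\geq 1$, the morphism $\Mbar_{1,X\amalg\{o\}}\to\Mbar_{h+1,X\amalg Y}$ that attaches at $o$ a fixed curve $C\in\Mbar_{h,Y\amalg\{o'\}}$.
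\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\zeta=\xi^*\omega$, for $\omega\in H^{a,0}(\Mbar_{2,X})$. It is invariant under the transposition of $p$ and $q$. For $x\in X$, the two surjections of Proposition \ref{prop:two_points} give two morphisms
\[
\Mbar_{1,(X\setminus\{x\})\amalg\{p,q\}}\rightrightarrows\Mbar_{1,X\amalg\{p,q\}}.
\]
Their composites with $\xi$ are isomorphic: each joins $p$ to $q$ by a rational component carrying $x$. Propositions \ref{prop:genus_one} and \ref{prop:two_points} now give $\zeta=0$.

(2) The map on cohomology does not depend on $C$. If $h=1$, take $C$ to be a smooth rational curve with two additional points glued together. The morphism then factors through $\xi:\Mbar_{1,X\amalg Y\amalg\{p,q\}}\to\Mbar_{2,X\amalg Y}$. If $h>1$, take the same curve with a curve of genus $h-1$ attached at one more point $y$. The morphism then factors through $\xi:\Mbar_{1,X\amalg Y\amalg\{y,p,q\}}\to\Mbar_{2,X\amalg Y\amalg\{y\}}$. In both cases, (1) applies.
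\end{proof}

\section{The rooted graph complex of a functor}
\label{sect:graphs}

In this section we define the complexes $\G_\gamma(F)$ and relate them to the cohomology of $\M_g$.

\subsection{The complex $\G_\gamma(F)$}

\begin{defn}
A {\em rooted graph} $\Gamma$ is a finite connected graph with a distinguished vertex $*$ of positive valence. The other vertices are called {\em ordinary}; each has a weight $w(v)\in\N$ such that $2w(v)+\val(v)\geq 3$. The {\em genus} of $\Gamma$ is $b_1(\Gamma)+\sum_v w(v)$. Write $E_\Gamma$ for the set of edges and $X_\Gamma$ for the set of half-edges at $*$.
\end{defn}

An edge $f$ is {\em contractible} if it does not meet $*$, or if it joins $*$ to an ordinary vertex of weight zero. When $f$ is contracted, the weights of its ends are added if it joins two ordinary vertices, and the weight increases by one if it is a loop.

There is a surjection $c_f:X_{\Gamma/f}\to X_\Gamma$. It is the identity if $f$ does not meet $*$. Otherwise it sends all the half-edges that have newly arrived at $*$ to the half-edge of $f$ at $*$, and fixes the others.

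\begin{defn}
For a functor $F$ and $\gamma\geq 1$, let $\G_\gamma(F)$ be the chain complex
\[
\bigoplus_\Gamma\big(\Or(E_\Gamma)\otimes F(X_\Gamma)^\vee\big)_{\mathrm{Aut}(\Gamma)},
\qquad
d[\Gamma,o,\varphi]=\sum_{f\ \mathrm{contractible}}[\Gamma/f,\ \iota_fo,\ \varphi\circ F(c_f)].
\]
The sum is over the isomorphism classes of rooted graphs of genus $\gamma$, and the degree is the number of edges.
\end{defn}

Two edges can be contracted in succession exactly when the component of $*$ in the subgraph that they form is a tree without weights. This condition and the resulting map on half-edges are independent of the order, so $d^2=0$. The construction is contravariant in $F$.

\begin{lem}
\label{lem:loops}
The rooted graphs whose ordinary vertices have weight zero and carry no loops span a subcomplex of $\G_\gamma(F)$, and its inclusion is a quasi-isomorphism.
\end{lem}

\begin{proof}
A graph with two edges that have the same ordinary ends contributes zero, since exchanging them reverses the orientation and fixes $X_\Gamma$. Hence contraction creates no loop at an ordinary vertex in a non-zero generator, and the given span is a subcomplex.

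Filter by the number of vertices. The graded differential contracts only the loops at ordinary vertices. The graded complex splits according to the graph obtained by contracting all such loops. Each summand is the coinvariants, under a finite group, of the tensor product of a vector space with one complex for each ordinary vertex of that graph. This complex is $\C$ if the vertex has weight zero. Otherwise it is the acyclic complex $\C\to\C$, whose terms correspond to one loop and to no loop. Thus the inclusion is a quasi-isomorphism on graded complexes.
\end{proof}

\subsection{Relating to the weight spectral sequence}

For a stable graph $\Gamma$ of genus $g\geq 2$, let $\Mbar_\Gamma$ be the product of the moduli spaces of stable curves attached to its vertices. The weight spectral sequence for $\M_g\subset\Mbar_g$ degenerates at the second page \cite{Del}. Its rows are the complexes of Getzler and Kapranov \cite{GK} (see also \cite{PW2}). Consequently, the dual of the part of type $(a,0)$ of $\gr^W_aH_c^{a+p}(\M_g)$ is the homology in degree $p$ of
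\begin{equation}
\label{eqn:GK}
\bigoplus_\Gamma\big(\Or(E_\Gamma)\otimes H^{a,0}(\Mbar_\Gamma)^\vee\big)_{\mathrm{Aut}(\Gamma)}.
\end{equation}
Here the degree is the number of edges. The differential is the sum, over all edges $f$, of $\iota_f$ tensored with the transpose of the pullback along $\Mbar_\Gamma\to\Mbar_{\Gamma/f}$.

\begin{thm}
\label{thm:summand}
For $a\geq 3$, the complex $S_{a+1}^\vee\otimes\G_{g-1}(\Lambda^{a-1}\Pbar)$ is a direct summand of (\ref{eqn:GK}).
\end{thm}

\begin{proof}
The K\"unneth formula decomposes (\ref{eqn:GK}) according to the distribution of the degree $a$ among the vertices. A vertex of genus zero carries no holomorphic form of positive degree. Let $C'$ be the sum of the components in which the whole degree is carried by one vertex of genus one. Let $C''$ be the sum of the others: in these, either two or more vertices have positive degree, or some vertex of genus at least two does.

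Contraction preserves $C''$, because two vertices of positive degree merge to a vertex of genus at least two.

For a component of $C'$, take the vertex of positive degree as the root. This gives a rooted graph of genus $g-1$, in which the weights are the genera of the other vertices. An edge that is not contractible is either a loop at the root or joins the root to a vertex of positive genus. Its term in the differential vanishes by Proposition \ref{prop:vanishing}. The terms for contractible edges are described by Proposition \ref{prop:genus_one}. Hence $C'$ is a subcomplex, isomorphic to $S_{a+1}^\vee\otimes\G_{g-1}(\Lambda^{a-1}\Pbar)$.
\end{proof}

\begin{cor}
\label{cor:rank}
Suppose that $m=10$, or that $m\geq 14$ is even. Then $\dim H_c^{m+1+p}(\M_g)$ is at least twice the rank of the map
\[
H_p\big(\G_{g-1}(\Lambda^mP)\big)\to H_p\big(\G_{g-1}(\Lambda^{m+1}P)\big)
\]
induced by the Koszul differential.
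\end{cor}

\begin{proof}
By Lemma \ref{lem:factor}, the map factors through $H_p(\G_{g-1}(\Lambda^m\Pbar))$. The hypothesis ensures that $S_{m+2}\neq 0$. Apply Theorem \ref{thm:summand} with $a=m+1$, and count the conjugate Hodge type $(0,a)$ as well.
\end{proof}

\section{The Koszul differential on rooted graphs}
\label{sect:koszul}

The goal of this section is Theorem \ref{thm:products}, which gives classes on which the map of Corollary \ref{cor:rank} is non-zero.

\begin{nota}
Let $A$ be the direct sum, over all $m$ and $\gamma$, of the subcomplexes of $\G_\gamma(\Lambda^mP)$ given by Lemma \ref{lem:loops}, together with a copy of $\C$ for the graph that consists of the root alone.
\end{nota}

A generator of $A$ is a graph with $m$ {\em marked} half-edges at the root, together with the product of all the edges and all the marked half-edges, each considered as odd. Here a half-edge stands for its indicator function in $\C[X_\Gamma]^\vee$. Up to a sign depending on the degree, the Koszul differential induces left multiplication by the sum of the half-edges at the root. We denote this multiplication by $\kappa$.

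\subsection{A description by monomials}

For a finite set $V$, consider the free graded-commutative algebra on odd generators $e_{vw}=e_{wv}$ and even generators $h_v$, where $v,w\in V\amalg\{*\}$. Extend these symbols bilinearly and linearly to indices in $U:=\C[V\amalg\{*\}]$. Let $\E(V)$ be the subalgebra generated by the symbols other than the $e_{vv}$ with $v\in V$, and put
\[
\E:=\bigoplus_{n\in\N}\E(\{1,\ldots,n\})_{\mathfrak{S}_n}.
\]
Disjoint union of the sets $V$ makes $\E$ a graded-commutative algebra.

A monomial represents a graph, possibly disconnected, with ordinary vertices $V$. The symbol $e_{vw}$ is an edge with no marked half-edge. The symbol $h_v$, called a {\em hair}, is the product $fx$, where $f$ is an edge from $*$ to $v$ and $x$ is a marked half-edge of $f$ at $*$. No symbol is needed for a loop with both halves marked: reversing that loop shows that the generator is zero.

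\begin{nota}
Let $L\subset\E$ be the ideal spanned by the monomials that have an ordinary vertex of valence at most two, and put $\Ah:=\E/L$.
\end{nota}

Then $A$ is the subalgebra of $\Ah$ spanned by the connected graphs. It is graded by the number of hairs, the number of edges (hairs included) and the genus. The genus is the number of edges minus $|V|$. All three are additive for the product.

For linear forms $\lambda,\mu$ on $U$, define odd derivations $I_{\lambda\mu}$, $R_\lambda$ and an even derivation $D_\lambda$ by
\[
I_{\lambda\mu}e_{xy}=\lambda(x)\mu(y)+\lambda(y)\mu(x),\qquad
R_\lambda e_{xy}=\lambda(x)h_y+\lambda(y)h_x,\qquad
D_\lambda h_x=\lambda(x),
\]
each being zero on the generators of the other kind. As a subscript, an element of $V\amalg\{*\}$ denotes the corresponding coordinate form, and $\one$ denotes the augmentation. Write $[v\mapsto y]$ for the substitution that removes $v$ from $V$ and replaces the index $v$ by $y$. Define operators on $\E$ by
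\begin{equation}
\label{eqn:d}
d_0:=\sum_{\{v,w\}\subset V,\ v\neq w}[w\mapsto v]I_{vw},
\qquad
\tilde d:=d_0+\sum_{v\in V}[v\mapsto *](I_{v*}-R_vD_v)-\sum_{v\in V}[v\mapsto 0]I_{v\one}.
\end{equation}

\begin{lem}
\label{lem:monomials}
One has $\tilde dL\subset L$. The induced operator $d$ on $\Ah$ is the edge contraction differential, and $\kappa=-R_*$ on $A$. Both $d$ and $\kappa$ are odd derivations.
\end{lem}

\begin{proof}
Let $v$ be an ordinary vertex of valence at most two in a monomial. Any term of $\tilde d$ that does not remove $v$, or merge it with another vertex, lies in $L$. We check that the other terms cancel. Below, $M$ does not involve $v$, and $y,y'\in(V\setminus\{v\})\amalg\{*\}$.
\begin{itemize}
\item For $M$, $h_vM$ and $h_v^2M$, these terms are zero.
\item For $e_{vy}M$, contraction gives $M$ and the last sum in (\ref{eqn:d}) gives $-M$.
\item For $e_{vy}e_{vy'}M$, the two contractions give $e_{yy'}M$ and $-e_{yy'}M$.
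\item For $h_ve_{vy}M$, contraction of $e_{vy}$ gives $h_yM$ and $-[v\mapsto *]R_vD_v$ gives $-h_yM$.
\end{itemize}
Thus $\tilde dL\subset L$.

On a monomial outside $L$, the last sum in (\ref{eqn:d}) vanishes, and the terms $d_0$ and $[v\mapsto*]I_{v*}$ contract the unmarked edges. Contracting a hair $h_v=fx$ replaces $fx$ by the sum of the other half-edges $y$ at $v$. If $y$ belongs to a second hair, the result has a loop with both halves marked and is zero. If $y$ belongs to $f'=e_{vw}$, then $yf'=-f'y=-h_w$. This gives the term $-[v\mapsto *]R_vD_v$. The same sign computation gives $\kappa=-R_*$. The derivation property follows from the formulae.
\end{proof}

\begin{exam}
\label{exam:cycles}
The following are cycles of $A$:
\[
u:=h_*,\qquad z:=e_{**},\qquad \tau:=h_1^3,
\]
where $V$ is empty for the first two and $V=\{1\}$ for the {\em tripod} $\tau$. They satisfy $\kappa u=0$, $\kappa z=-2u$ and $\kappa\tau=0$.
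\end{exam}

\begin{nota}
Let $\Bh\subset\Ah$ be the span of the monomials in which the index $*$ does not occur, with the differential $d_0$. Let $\pi:\Ah\to\Bh$ be the algebra map that sets this index equal to zero, and put $B:=\pi(A)$.
\end{nota}

Contracting an edge at the root always leaves an index $*$, since ordinary vertices have valence at least three. Hence $\pi$ is a chain map.

The algebra $\Bh$ is free on the monomials that are connected by unmarked edges, and $d_0$ preserves their span. The subalgebra $B$ is generated by those that have at least one hair. Writing $B^c$ for the span of the latter, the K\"unneth formula gives
\begin{equation}
\label{eqn:free}
H(B)=\Sym\,H(B^c),\qquad H(B)\subset H(\Bh).
\end{equation}

\subsection{Using the root as a base point}
\label{subsect:base}

The base point $*$ identifies $U/\C{*}$ with the augmentation ideal of $U$, by $v\mapsto v-*$. We extend this map to an involution of $U$.

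\begin{defn}
Let $\sigma$ be the involution of the algebra $\E$ induced by the substitution $v\mapsto v-*$ for $v\in V$, and $*\mapsto-*$.
\end{defn}

The substitution does not increase the valence of any ordinary vertex. Hence $\sigma$ preserves $L$ and acts on $\Ah$. It preserves the numbers of hairs, edges and ordinary vertices, and $\pi\sigma=\pi$.

\begin{prop}
\label{prop:sigma}
On $\Ah$, the operator $d':=\sigma d\sigma$ is $d_0+\sum_{v\in V}[v\mapsto*]I_{v*}$. That is, it contracts the unmarked edges and does not contract the hairs.
\end{prop}

\begin{proof}
On linear forms, composition with $\sigma$ fixes each $v\in V$, sends $*$ to $-\one$, and sends $\one$ to $-*$. Therefore $I_{vw}$, $R_v$ and $D_v$ commute with $\sigma$ for $v,w\in V$, and
\[
I_{v*}\sigma=-\sigma I_{v\one},\qquad I_{v\one}\sigma=-\sigma I_{v*}.
\]
The substitution $[w\mapsto v]$ commutes with $\sigma$, whereas
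\[
[v\mapsto*]\sigma=\sigma[v\mapsto0],\qquad[v\mapsto0]\sigma=\sigma[v\mapsto*].
\]
Inserting these identities in (\ref{eqn:d}) gives
\[
\sigma\tilde d\sigma=d_0+\sum_{v\in V}[v\mapsto*]I_{v*}-\sum_{v\in V}[v\mapsto0](I_{v\one}+R_vD_v).
\]
The last sum vanishes on a monomial whose ordinary vertices all have valence at least three, because the index $v$ still occurs after applying $I_{v\one}$ or $R_vD_v$.
\end{proof}

\begin{cor}
\label{cor:lift}
For a cycle $b\in B$, the component $\tilde b$ of $\sigma b$ in $A$ is a cycle, and $\pi\tilde b=b$.
\end{cor}

\begin{proof}
We have $d'b=d_0b=0$, so $d\sigma b=0$. The projection $\Ah\to A$ that kills the disconnected graphs commutes with $d$ and with $\pi$. Finally, $\pi\sigma b=b$.
\end{proof}

\begin{prop}
\label{prop:uz}
Let $Z\in H(A)$ be homogeneous, and let $\delta,\varepsilon\in\{0,1\}$. If $\pi\kappa Z\neq0$ in $H(B)$, then $\kappa(Zu^\delta z^\varepsilon)\neq0$ in $H(A)$.
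\end{prop}

\begin{proof}
Let $K\subset\Ah$ be the span of the monomials in which every ordinary vertex is joined to $*$ by a path of unmarked edges. By Proposition \ref{prop:sigma}, $(\Ah,d')=\Bh\otimes K$ as differential graded algebras. Thus $\sigma$ induces an algebra map
\[
H(A)\to H(\Bh)\otimes H(K).
\]

The algebra $K$ is bigraded by the number of hairs and by the first Betti number of the graph of unmarked edges, and $d'$ preserves this bigrading. In bidegree $(0,0)$ it is spanned by the unit, since a non-trivial tree has a leaf other than the root. So, for any $Y\in H(A)$, the component of $\sigma Y$ in bidegree $(0,0)$ is $\pi Y\otimes1$.

The cycle $c:=u^\delta z^\varepsilon\in K$ has bidegree $(\delta,\varepsilon)$, and $\sigma c=\pm c$. If it were a boundary, $K$ would contain a monomial with exactly one ordinary vertex $v$ and at most one hair. This is impossible: $e_{v*}$ is odd, so $v$ would have valence at most two. Hence $[c]\neq0$ in $H(K)$.

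Now $\kappa(Zc)=(\kappa Z)c\pm Z\kappa c$. By Example \ref{exam:cycles}, $\kappa c$ is a multiple of $u^{\delta+1}$. It follows that the component of $\sigma\kappa(Zc)$ in bidegree $(\delta,\varepsilon)$ is $\pm\pi\kappa Z\otimes[c]$. This is non-zero, by (\ref{eqn:free}).
\end{proof}

\subsection{Classes detected by the Koszul differential}

For $\ell\geq3$, Kontsevich's complex $\GC_\ell$ is the subcomplex of $\Bh$ spanned by the connected monomials on $V$ that have no hairs and have first Betti number $\ell$. It is graded by the number of edges.

\begin{lem}
\label{lem:alpha}
The formula $\alpha(M):=\sum_{v\in V}(\val(v)-2)h_vM$ defines a chain map $\alpha:\GC_\ell\to B^c$ that is injective on homology. It takes values in genus $\ell$, with one hair.
\end{lem}

\begin{proof}
The numbers $\val(v)-2$ add when an edge is contracted, so $\alpha$ is a chain map.

On the part of $B^c$ with one hair and genus $\ell$, define $\rho(h_vM):=M\bmod L$. If $M\notin L$, then $\rho$ clearly commutes with $d_0$ on $h_vM$. If $M\in L$, then $v$ is bivalent in $M$ and $d_0M=\tilde dM\in L$, so $\rho d_0(h_vM)=0$. Thus $\rho$ is a chain map. The composite $\rho\alpha$ is multiplication by $\sum_v(\val(v)-2)=2\ell-2$.
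\end{proof}

The complex $\GC_3$ is spanned by the tetrahedron $T:=\prod_{1\leq v<w\leq4}e_{vw}$, on which $\mathfrak{S}_4$ acts trivially. Put
\[
x:=h_1T,\qquad y:=h_1h_2\,e_{13}e_{14}e_{23}e_{24}e_{34}.
\]

\begin{lem}
\label{lem:xy}
The elements $x$, $y$ and $\tau$ represent non-zero classes in $H(B^c)$, and $\pi\kappa\tilde x=\pm3y$.
\end{lem}

\begin{proof}
Since $\alpha(T)=4x$, the statement for $x$ follows from Lemma \ref{lem:alpha}.

The automorphism group of the graph underlying $y$ is generated by $(12)$ and $(34)$. Each induces an even permutation of the unmarked edges, so $y\neq0$. Each unmarked edge lies in a triangle, so $d_0y=0$. All the vertices of $y$ and $\tau$ are trivalent, whereas contraction creates a vertex of valence at least four. Hence neither is a boundary.

In $\sigma x$, modulo $L$, only the vertex $1$ can lose a half-edge, and it can lose only one. Moving the lower end of the hair to the root disconnects the graph. Therefore
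\[
\tilde x=x-\sum_{w=2}^4h_1T_w,
\]
where $T_w$ is $T$ with $e_{1w}$ replaced by $e_{*w}$. The three terms of the sum are equal in $\Ah$, since permutations of $\{2,3,4\}$ fix $T$. Finally, $\kappa x=0$ and $\kappa(h_1T_2)=\pm y$.
\end{proof}

\begin{thm}
\label{thm:products}
Let $s\geq1$, $t\geq0$ and $\delta,\varepsilon\in\{0,1\}$. Let $\theta\in\GC_\ell$ and $\theta'\in\GC_{\ell'}$ be homogeneous cycles that represent non-zero classes, where $\ell\geq3$, $\ell'>3$, and $\theta'$ has an even number of edges. Put $b:=\alpha(\theta)$ and $b':=\alpha(\theta')$. Then
\[
\kappa\big(\tilde x^{\,s}\,\tau^t\,\tilde b'\,\tilde b\,u^\delta z^\varepsilon\big)\neq0\quad\mbox{in }H(A).
\]
\end{thm}

\begin{proof}
Put $Z:=\tilde x^{\,s}\tau^t\tilde b'\tilde b$. By Proposition \ref{prop:uz}, it suffices to show that $\pi\kappa Z\neq0$. The elements $\tilde x$, $\tau$ and $\tilde b'$ are even, so Lemma \ref{lem:xy} gives
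\begin{equation}
\label{eqn:leibniz}
\pi\kappa Z=\pm3s\,y\,x^{s-1}\tau^tb'b+x^s\tau^t(\pi\kappa\tilde b')\,b+x^s\tau^tb'(\pi\kappa\tilde b).
\end{equation}
Choose a homogeneous basis of $H(B^c)$ that contains $y$, and consider the terms of (\ref{eqn:leibniz}) in which $y$ occurs, using (\ref{eqn:free}).

The class $\pi\kappa\tilde b'$ has two hairs and genus $\ell'$. Every generator of $H(B)$ has at least one hair, so the only monomial with two hairs that involves $y$ is $y$ itself, which has genus three. Hence $y$ does not occur in the second term. If $\ell>3$, the same argument applies to the third term. If $\ell=3$, then $b$ is a multiple of $x$, and the third term is $1/s$ times the first.

In both cases, the part of $\pi\kappa Z$ that involves $y$ is a non-zero multiple of $y\,x^{s-1}\tau^tb'b$. By Lemmas \ref{lem:alpha} and \ref{lem:xy}, the classes $x$, $\tau$ and $b'$ are non-zero even elements of $H(B^c)$, so they are not zero divisors in $\Sym\,H(B^c)$. The classes $y$ and $b$ are non-zero elements of $H(B^c)$ with different numbers of hairs, so $yb\neq0$. The product is therefore non-zero.
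\end{proof}

\section{Lower bounds for the cohomology of $\M_g$}
\label{sect:bounds}

We now choose the parameters in Theorem \ref{thm:products} so as to reach a prescribed genus and degree.

\begin{thm}
\label{thm:propagation}
Let $\ell\geq3$ and $0\leq r\leq\ell-3$. If $k\geq r+8$ and $g-k\geq\ell-r+9$, then
\[
\dim H_c^{2g+k}(\M_g)\geq2\dim H_{2\ell+r}(\GC_\ell).
\]
\end{thm}

\begin{proof}
Write $k-r=2q+3-\varepsilon$, with $\varepsilon\in\{0,1\}$ and $q\geq3$. Put $(s,t):=(1,q-1)$ if $q\neq4$, and $(s,t):=(2,2)$ if $q=4$. Choose $\delta\in\{0,1\}$ such that
\[
m:=s+3t+2+\delta
\]
is even. Then $m=10$ for $q\in\{3,4\}$, and $m\geq16$ for $q\geq5$. In all cases, $s+t=q$ and $s+\delta\leq2$. Put
\[
\ell':=(g-k)-(\ell-r)+2-s-\delta-2\varepsilon.
\]
The hypothesis gives $\ell'\geq7$. By Theorem \ref{thm:GC} (2), there is a cycle $\theta'$ that represents a non-zero class in $H_{2\ell'}(\GC_{\ell'})$.

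For a cycle $\theta\in\GC_\ell$ with $2\ell+r$ edges, the factors in Theorem \ref{thm:products} have the following gradings:
\[
\begin{array}{l|cccccc}
&\tilde x&\tau&\tilde b'&\tilde b&u&z\\
\hline
\mbox{hairs}&1&3&1&1&1&0\\
\mbox{edges}&7&3&2\ell'+1&2\ell+r+1&1&1\\
\mbox{genus}&3&2&\ell'&\ell&1&1
\end{array}
\]
Their product thus has $m$ hairs, genus $3s+2t+\ell+\ell'+\delta+\varepsilon=g-1$, and
\[
p:=7s+3t+2\ell+2\ell'+r+2+\delta+\varepsilon
\]
edges. One has $m+1+p-2g=2s+2t+3-\varepsilon+r=k$.

The product depends linearly on $\theta$. Let $\theta$ range over a space of cycles that maps isomorphically to $H_{2\ell+r}(\GC_\ell)$. By Theorem \ref{thm:products} and Lemma \ref{lem:loops}, the map in Corollary \ref{cor:rank} has rank at least $\dim H_{2\ell+r}(\GC_\ell)$. The result follows from that Corollary.
\end{proof}

\begin{thm}
\label{thm:main}
The three statements of Theorem \ref{THM:main} hold.
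\end{thm}

\begin{proof}
Put $k:=4g-6-j$. Then $H^j(\M_g)$ is dual to $H_c^{2g+k}(\M_g)$, and $g-k=j-3g+6$.

(1) The hypotheses are $k\geq8$ and $g-k\geq12$. Apply Theorem \ref{thm:propagation} with $\ell=3$ and $r=0$.

(2) Apply Theorem \ref{thm:propagation} with $\ell=g-k-9$ and $r=0$. Choose $\beta<\beta'<\beta_0$. For large $g$, Theorem \ref{thm:GC} (2) bounds the dimension below by $(\beta')^{g-k-9}$, which exceeds $\beta^g$.

(3) Suppose first that $n$ is large, and let $\ell$ be the even element of $\{n-12,n-11\}$. By Theorem \ref{thm:GC} (1) and (3), there is an $r$ with $0\leq r\leq\ell-3$ such that
\[
\dim H_{2\ell+r}(\GC_\ell)\geq(c_0\ell)^\ell/\ell.
\]
One has $k\geq n-6\geq\ell+5\geq r+8$ and $g-k\geq n+6\geq\ell-r+9$. Theorem \ref{thm:propagation} therefore applies, and gives $\dim H^j(\M_g)\geq(cn)^n$ for a constant $c>0$ that is independent of $g$ and $j$. For the finitely many other values of $n\geq14$, the group is non-zero by (1), and it suffices to decrease $c$.
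\end{proof}

\begin{exam}
The same argument also reaches the middle degree. For odd $t\geq3$, the cycle $\tilde x\tau^t$ has $3t+1$ hairs, $3t+7$ edges and genus $2t+3$, and $\pi\kappa(\tilde x\tau^t)=\pm3y\tau^t\neq0$. Corollary \ref{cor:rank} shows that $H^{3g-3}(\M_g;\Q)\neq0$ for all $g\geq10$ with $g\equiv2\pmod4$.
\end{exam}

\begin{rem}
\
\begin{enumerate}
\item The complex (\ref{eqn:GK}) vanishes when $a+p>3g-3$. Holomorphic forms therefore give no information on $H^j(\M_g)$ for $j<3g-3$.
\item For $3<\lambda<4$ and $j\sim\lambda g$, Theorem \ref{THM:main} (3) bounds $\log\dim H^j(\M_g)$ below by a positive multiple of $g\log g$. This is the correct order of magnitude. Indeed, $H^*(\M_g)$ injects into $H^*(\M_{g,1})$, which is computed by a complex of ribbon graphs with at most $6g-3$ edges.
\end{enumerate}
\end{rem}

\appendix

\section{Recollections on Kontsevich's graph complex}
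\label{sect:GC}

This appendix states the results on $\GC_\ell$ that are used in Section \ref{sect:bounds}. The complex is generated by the connected graphs without loops that have first Betti number $\ell$ and all valences at least three. An orientation is an ordering of the edges up to even permutation, and the differential is edge contraction. By \cite{CGP}, the group $H_p(\GC_\ell)$ is dual to $W_0H_c^p(\M_\ell)$.

\begin{thm}
\label{thm:GC}
\
\begin{enumerate}
\item \cite{Wil} $H_p(\GC_\ell)=0$ unless $2\ell\leq p\leq3\ell-3$.
\item \cite{Wil,Brown,CGP} $H_{2\ell}(\GC_\ell)\neq0$ for $\ell=3$, $\ell=5$ and all $\ell\geq7$. For $1<\beta<\beta_0$, its dimension exceeds $\beta^\ell$ for all large $\ell$.
\item \cite{Bor} There is a constant $c_0>0$ such that the Euler characteristic of $\GC_\ell$ has absolute value at least $(c_0\ell)^\ell$ for all large even $\ell$.
\end{enumerate}
\end{thm}

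\begin{rem}
The second statement combines two theorems. Willwacher identified the dual of $\bigoplus_\ell H_{2\ell}(\GC_\ell)$ with the Grothendieck--Teichm\"uller Lie algebra, and Brown showed that the latter contains a free Lie algebra on generators of weights $3,5,7,\ldots$. The third statement is a weak form of Borinsky's asymptotic formula. It is used only for Theorem \ref{THM:main} (3).
\end{rem}

\end{document}
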